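# Harmonic diffeomorphisms between prescribed Riemann surfaces

Claude

*Autonomous unpublished manuscript*

By a theorem of Heinz [Hz], no harmonic diffeomorphism takes the unit disk $\mathbb D$ onto the Euclidean plane. Schoen [S] extended this to complete targets of nonnegative curvature. He also asked whether a harmonic diffeomorphism forces two Riemann surfaces to be quasi-conformally equivalent. For the pair $\mathbb C$, $\mathbb H^2$, Au, Tam and Wan [A-T-W] approached this through the Hopf differential and excluded large families of transcendental differentials. The answer turned out to be negative. Markovic [M1] found a counterexample of infinite type, and Collin and Rosenberg [C-R] mapped $\mathbb C$ onto $\mathbb H^2$. This leaves the problem behind Schoen's question: *given a Riemann surface $X$, a complete hyperbolic surface $Y$ and a homeomorphism $f:X\to Y$, when is $f$ homotopic to a harmonic diffeomorphism?*

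We begin with some standard facts. All surfaces are connected and oriented, and we may assume that maps preserve orientation. Write the metric of $Y=\mathbb H^2/\Gamma$ as $g_Y=\sigma^2|dw|^2$. If $h:X\to Y$ is a harmonic diffeomorphism, the conformal metric $g=\sigma^2(h)|h_z|^2|dz|^2$ satisfies
$$
h^*g_Y\le 4g,\qquad K_g\,dA_g=-h^*dA_Y. \tag{0.1}
$$
The second relation is the Bochner formula, and the first shows that $g$ is complete. Conversely, harmonic diffeomorphisms arise as Gauss maps of constant mean curvature surfaces in Minkowski space [C-T], [Wn]. An end of $X$ is a *puncture* if it has a neighborhood conformal to a punctured disk.

The problem was solved for closed surfaces by Sampson [Sa] and Schoen and Yau [S-Y], and for punctured surfaces of finite area by Lohkamp [Lo]. For quasi-conformal $f$, existence follows from Markovic's proof of the Schoen conjecture [M2]. Less is known outside the quasi-conformal class. Gupta [Gu] maps punctured surfaces onto crowned surfaces, which are not complete. Mazet, Rodríguez and Rosenberg [M-R-R] show that a surface $Y$ of finite type and infinite area is the image of *some* parabolic surface, whose conformal structure is not prescribed. They also show that logarithmic area growth of $Y$ forces $X$ to be parabolic.

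In this paper we prescribe both surfaces and the homotopy class. We prove the following.

1. Let $Y$ have finite topological type. Alternatively, let $Y$ have no arbitrarily short closed geodesics, and let its injectivity radius be bounded on the convex core. Then **$f$ is homotopic to a harmonic diffeomorphism if and only if every cusp of $Y$ corresponds to a puncture of $X$** (Corollary 5.1). Nothing else is assumed about $X$.
2. The same holds for the much larger class of *wide* surfaces, which is defined by the convergence of a series in each end (Theorem 5.1).
3. The series is sharp. Let $Y$ be a chain of pairs of pants with bounded cuffs, the connecting cuffs having lengths $\ell_n$, and put $L_n=\sum_{i\le n}(1+\log^+(1/\ell_i))$. If $\sum n^{-2}\log L_n<\infty$, the conclusion of (1) holds. If the series diverges, $X$ must be parabolic (Theorem 5.2).

So for these targets the cusps are the only obstruction. For example, although $\mathbb D$ cannot be mapped onto $\mathbb C$, the complement of any infinite closed discrete set in $\mathbb D$ admits a harmonic diffeomorphism onto $\mathbb C\setminus(\mathbb Z+i\mathbb Z)$ with its Poincaré metric.

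Where its Hopf differential is large, a harmonic diffeomorphism nearly collapses horizontal strips onto geodesics [Wf], [My], [HTTW]. We reverse this picture. We choose an ideal triangulation of $Y$ with large weights on its edges. It determines a constant mean curvature surface whose Gauss map covers $Y$, and whose conformal structure is close to that of a union of Euclidean half-planes glued along the dual graph. The task is to draw this graph in $X$. The graph must branch very often, and each branching uses up area $\pi$ in $Y$. This is the source of the series. The inductive scheme, in which a small quasi-conformal error is removed by re-embedding a piece of $X$, is taken from the work of Bishop and Rempe [B-R] on equilateral triangulations.

In §1 we prove the obstruction. In §2 we construct harmonic diffeomorphisms from weighted tessellations. In §3 we define wide surfaces and find disjoint rays in them, which supply the vertices of the triangulation. In §4 we carry out the inductive step, and in §5 we prove the main results and give examples.

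## §1 Results on non-existence of harmonic diffeomorphisms

The following argument is that of [S] and [M-R-R], with their logarithmic bound replaced by an integral.

**Theorem 1.1.** *Let $h:X\to Y$ be a harmonic diffeomorphism, and let $E\subset Y$ be a closed noncompact subsurface with nonempty smooth compact boundary. Let $A(r)$ be the area of the $r$-neighborhood of $\partial E$ in $E$. If*
$$
\int_1^\infty\frac{dr}{rA(r)}=\infty,
$$
*then $h^{-1}(E)$ is parabolic.*

*Proof.* Give $h^{-1}(E)$ the complete metric $g$. Let $B(r)$ be the $r$-neighborhood of its boundary, and $V(r)$ the area of $B(r)$. By (0.1), $\int_{B(r)}|K_g|\,dA_g\le A(2r)$. Let $j(s,u)$ be the Jacobian of the normal exponential map of the boundary. Up to the cut locus $j_{uu}=|K_g|j$, so
$$
j(s,u)\le 1+Cu+u\int_0^u|K_g|\,j .
$$
Integrating in $s$ and $u$ gives $V(r)\le Cr^2(1+A(2r))$ for $r\ge1$. Hence $\int^\infty r\,dr/V(r)=\infty$, which implies parabolicity [G]. ∎

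Taking $E$ of finite area, we recover the following fact from [M-R-R].

**Corollary 1.1.** *Under a harmonic diffeomorphism $X\to Y$, every cusp of $Y$ corresponds to a puncture of $X$.*

## §2 Weighted tessellations and harmonic diffeomorphisms

A *tile* is an ideal triangle in $\mathbb H^2$, or an ideal polygon whose vertices form an orbit of a cyclic parabolic group. Each side of a tile has a *midpoint*, the foot of the perpendicular from the opposite vertex or from the parabolic fixed point.

A *weighted tessellation* is a family of tiles with disjoint interiors, connected through common sides, in which every side $e$ belongs to exactly two tiles and has a weight $W_e\ge1$. Its dual graph is a tree. The union of the tiles is convex, but need not be all of $\mathbb H^2$.

The *shear* $\sigma_e$ is the signed distance between the two midpoints of $e$. Up to a bounded error it is the logarithm of a cross-ratio of four points: the ends of $e$ and a next vertex of each tile. If these points have mutual distances at least $\delta$ on the unit circle, then
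$$
|\sigma_e|\le 2\log(1/\delta)+C. \tag{2.1}
$$

Insert a strip $e\times[0,W_e]$, with coordinates $(s,y)$, along each side. This gives the *grafted surface* $M$. Let $\nu:M\to\mathbb H^2$ collapse the strips, and regard $\mathbb H^2$ as the hyperboloid in $\mathbb R^{2,1}$. Let $p:M\to\mathbb R^{2,1}$ be continuous, constant on tiles, and satisfy $dp=n_e\,dy$ on strips. Here $n_e$ is the unit normal of $e$ in the direction of increasing $y$.

For $T>0$, let $g_T$ be $T^2$ times the hyperbolic metric on tiles and $T^2ds^2+dy^2$ on strips. This metric is complete. We also allow the degenerate case $M=e\times\mathbb R$.

A *regular domain* is an open set which is the intersection of the futures of a family of null planes, at least two of them non-parallel. We use three known results.

**Theorem.** (a) (Mess [Ms]; Benedetti–Bonsante [B-B, Chapter 3].) *The map $(m,T)\mapsto p(m)+T\nu(m)$ is a homeomorphism of $M\times(0,\infty)$ onto a regular domain $D$. Each level set of $T$ is a Cauchy surface of $D$, and $\langle y-p(m),\nu(m)\rangle\le0$ for all $y\in\overline D$.*

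(b) (Bonsante–Seppi–Smillie [B-S-S].) *Every regular domain is the domain of dependence of exactly one entire spacelike surface of mean curvature $1$.*

(c) (Cheng–Yau [C-Y], Treibergs [Tr], Choi–Treibergs [C-T].) *Such a surface is complete and convex, and its Gauss map is harmonic. The Gauss map either takes values in a geodesic or is a diffeomorphism onto an open convex subset of $\mathbb H^2$.*

Let $\Sigma\subset D$ be the surface given by (b), and $\mathcal N$ its Gauss map. Each ray $T\mapsto p(m)+T\nu(m)$ meets $\Sigma$ once, so $\Sigma$ is the graph of a function $T$ on $M$. Its induced metric is $I=g_T-dT^2$. In the degenerate case $T\equiv\frac12$. Estimates like the next one appear in [A-B-B-Z] and [B-S-S].

**Lemma 2.1.** *On $\Sigma$ we have $\frac12\le T\le1$, $\ \cosh d(\mathcal N,\nu)\le 2T$, and $\frac14g_{1/2}\le I\le4g_{1/2}$.*

*Proof.* Let $x\in\Sigma$, and let $y\in D$ lie in the past of $x$. The causal future of $y$ meets $\Sigma$ in a compact set. On it the Lorentzian distance from $y$ has a maximum $t$. At the maximum point $\Sigma$ touches the hyperboloid $y+t\mathbb H^2$ from the past, so $1\le1/t$. Taking $y=p(m)+\epsilon\nu(m)$ gives $T\le1$.

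The principal curvatures of $\Sigma$ lie in $[0,2]$. So for $s<\frac12$ the parallel surface $\Sigma-s\mathcal N$ is complete, hence entire, and convex. Let $y,y'$ be two of its points, let $\mathcal N'$ be the normal at $y'$, and let $u\in\mathbb H^2$. Then
$$
\langle y+su-(y'+s\mathcal N'),\mathcal N'\rangle=\langle y-y',\mathcal N'\rangle+s(\langle u,\mathcal N'\rangle+1)\le0 .
$$
Thus $y+s\mathbb H^2$ lies in the closed future of $\Sigma$, hence in $D$. Since $D$ is cut out by null planes, $y\in\overline D$. Applying (a) to $y=x-s\mathcal N$ gives $s\cosh d(\mathcal N,\nu)\le T$. Now let $s\to\frac12$.

Finally $|dT|_{g_T}=\tanh d(\mathcal N,\nu)\le\sqrt3/2$, which gives the bounds on $I$. ∎

**Lemma 2.2.** *Let $(M_k,m_k)$ and $(M,m)$ be pointed grafted surfaces. Suppose that for each $L$ and all large $k$, their balls of radius $L$ are isomorphic, together with their tiles and strips. Then $I_k\to I$ uniformly on compact subsets of each tile and strip.*

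*Proof.* After isometries of $\mathbb R^{2,1}$, the maps $p$ and $\nu$ agree on these balls. By Lemma 2.1 the surfaces $\Sigma_k$ are uniformly spacelike over compact sets, and their second fundamental forms are bounded. So a subsequence converges smoothly to a surface of mean curvature $1$. The limit is a graph over $M$ with $\frac12\le T\le1$ and metric at least $\frac14g_{1/2}$. It is therefore complete and entire. It lies between two Cauchy surfaces of $D$, so its domain of dependence is $D$. By (b) it is $\Sigma$. ∎

Now let the weighted tessellation be invariant under a torsion-free Fuchsian group $\Gamma'$. We assume that the stabilizer of each parabolic tile is the cyclic group defining it. By uniqueness, $T$ is invariant and $\mathcal N$ is equivariant. The quotient of the dual tree is a ribbon graph $G$. It has trivalent vertices for the triangles and univalent vertices for the parabolic tiles.

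For each edge of $G$ take a Euclidean strip $\mathbb R\times[0,W_e]$. At each vertex glue the boundary half-lines of consecutive strips. We obtain a flat surface $S(G)$, which contains $G$ as the union of the segments $\{0\}\times[0,W_e]$. The components of $S(G)\setminus G$ are the *faces*. In all our cases they are half-planes, and their lifts correspond to the ideal vertices.

We compare $M/\Gamma'$ with $S(G)$, using the coordinate $x=s/2$ on strips. Consider an ideal triangle with strips of height $\frac13$ along its sides. Fix a symmetric quasi-conformal map from this figure onto the three strips glued to each other. We take it to be the identity on the outer lines, with $x$ measured from the midpoints. It exists because the spikes of the triangle become thin, and their horocycles join points with equal $|x|$. Do the same for the quotient of a parabolic tile, sending the cusp to the univalent vertex.

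On the rest of each strip use a linear shear, whose slope is at most $3|\sigma_e|/(2W_e)$. Together these maps identify $M/\Gamma'$ with $S(G)$ minus its univalent vertices. Let $c(G)$ be the conformal structure which $I$ induces on $S(G)$.

**Proposition 2.1.** *Suppose $|\sigma_e|\le W_e$ for all $e$.*

(i) *The dilatation of $c(G)$ with respect to the flat structure is bounded by an absolute constant.*

(ii) *Suppose every finite set of tiles and weighted sides of the tessellation for $G$ occurs in the tessellation for $G_k$ when $k$ is large. Then $c(G_k)\to c(G)$ almost everywhere on each strip.*

(iii) *Consider points of a strip at distance at least $L$ from its boundary, where $|\sigma_e|\le W_e/L$. At such points the dilatation tends to $1$ as $L\to\infty$, uniformly.*

(iv) *If the ideal vertices are dense in $\partial\mathbb H^2$, then $\mathcal N$ induces a harmonic diffeomorphism from $(S(G),c(G))$, minus its univalent vertices, onto $\mathbb H^2/\Gamma'$.*

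*Proof.* Part (i) follows from Lemma 2.1, and (ii) from Lemma 2.2. Part (iii) is Lemma 2.2 with the degenerate limit. In (iv) the tiles cover $\mathbb H^2$, so by Lemma 2.1 every point is within bounded distance of the image of $\mathcal N$. By (c) this image is open and convex, so it is $\mathbb H^2$. ∎

From now on $\hat Y$ denotes $Y$ with a *marked point* added at each cusp. We assume that the cusps correspond to punctures of $X$, and $\hat X$ denotes $X$ with those punctures filled in and marked. Fix a complete metric on $\hat X$. Until §5 we assume that $\hat Y$ is noncompact. The next lemma is a variant of the re-embedding result of [B-R].

**Lemma 2.3.** *Let $F:\hat Y\to\hat X$ be a locally quasi-conformal homeomorphism respecting marked points, and let $Z\subset\hat Y$ be compact. Let $c_k$ be conformal structures on $Z$ of uniformly bounded dilatation which converge in measure to $F^*X$. Then for large $k$ there are homeomorphisms $F_k$ of the same kind, homotopic to $F$ as maps $Y\to X$, such that $F_k^*X=c_k$ on $Z$ and $F_k\to F$ uniformly.*

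*Proof.* Choose a compact smooth subsurface $X_1$ containing $F(Z)$ in its interior. Embed it conformally in a closed Riemann surface $\mathcal R$. Keep the marked points of $X_1$, and mark three more points outside it. Let $\mu_k$ be the Beltrami coefficient of $F_*c_k$, extended by $0$.

A nonzero holomorphic quadratic differential cannot vanish on a disk. So there is a linear family $\mu(a)$ of Beltrami coefficients, supported in a disk outside $X_1$, such that $a\mapsto[\mu(a)]$ is a chart of the Teichmüller space of $\mathcal R$ on a small closed ball.

Normalized solutions of the Beltrami equation are continuous under bounded convergence in measure. Hence $a\mapsto[\mu_k+\mu(a)]$ converges to this chart uniformly. By degree theory there are $a_k\to0$ for which $\mu_k+\mu(a_k)$ is trivial. It is then the coefficient of a self-map $g_k$ of $\mathcal R$, homotopic to the identity relative to the marked points, and $g_k\to\mathrm{id}$ uniformly.

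On the interior of $X_1\setminus F(Z)$ the maps $g_k$ are conformal, so there the convergence is smooth. Interpolate to the identity near $\partial X_1$, extend by the identity to $\hat X$, and put $F_k=g_k\circ F$. ∎

## §3 Disjoint rays in wide surfaces

A *lasso* is an arc followed by a simple closed curve which is not contractible in $Y$. A *string* consists of a ray and pairwise disjoint lassos attached to it at successive points. We require it to be a graph in $Y$ which is properly embedded in $\hat Y$ and lies within bounded distance of the convex core. Let $r_n$ be the total length of the first $n$ lassos and of the ray up to the $n$-th. The string is *good* if
$$
\sum_n n^{-2}\log r_n<\infty .
$$

**Definition.** $Y$ is *wide* if, for every compact $K\subset\hat Y$, each component of $\hat Y\setminus K$ which is not relatively compact contains a good string or an embedded hyperbolic half-plane.

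A *gauge* is an increasing function $\psi\ge2$ with $\sum_j2^{-j}\log\psi(2^j)<\infty$. Then $\log\psi(x)=o(x)$, and $C\psi(Cx)$ is again a gauge for $C\geq1$.

A map $\zeta$ from a subset of an interval to $\partial\mathbb H^2$ is *tame* if it is strictly increasing for the cyclic order and satisfies the following estimate. On each compact subinterval there is a gauge $\psi$ such that, for $0<\lambda'-\lambda\le1$, the arc from $\zeta(\lambda)$ to $\zeta(\lambda')$ has length at least
$$
\exp\bigl(-\psi(1/(\lambda'-\lambda))\bigr).
$$

Let $J$ be a compact interval. Remove from $J\times[0,\infty)$ a locally finite family of disjoint compact *slits* $\{\lambda_i\}\times[u_i,u_i']$ with $u_i>0$. Consider an embedding of the rest in $Y$ which tends to infinity in $\hat Y$ as $u\to\infty$. The image of $J\times\{0\}$ is the *base*. For $\lambda\notin\{\lambda_i\}$, the image of $\{\lambda\}\times[0,\infty)$ is the *line* with label $\lambda$.

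We call the embedding a *fan* if the lifts of the lines from one lift of the base converge to points $\zeta(\lambda)\in\partial\mathbb H^2$, and $\zeta$ is tame.

**Lemma 3.1.** *Every half-plane, and every neighborhood of a good string, contains a fan.*

*Proof.* In a half-plane take the geodesic rays orthogonal to a compact geodesic segment, with no slits.

A thin regular neighborhood of a string is a half-strip with one hole for each lasso. Identify its interior with a slit strip over $[0,1]$, the slit $\lambda_i$ corresponding to the $i$-th lasso. Here $\lambda_1,\lambda_2,\dots$ are the dyadic rationals in order of increasing denominator. We arrange that each line passes the $i$-th hole either along the ray or with one detour around the lasso, up to homotopy. Then the loop $\gamma_i$, which follows a line to the $i$-th slit, encircles it and returns, is homotopic to a loop of length at most $Cr_i$.

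The lifted lines converge. Indeed, the accumulation set of one of them is a connected subset of the limit set. If it were an arc, the lift would cross the axis of some hyperbolic element at arbitrarily late times. This contradicts properness in $Y$.

Let $\lambda<\lambda'$. There is $i\le4/(\lambda'-\lambda)$ with $\lambda<\lambda_i<\lambda'$. The two lines and the part of the base between them form a properly embedded line $a\subset Y$. Its lift $\tilde a$ bounds a region $V$ on the side of the strip. The ideal boundary of $V$ is the arc from $\zeta(\lambda)$ to $\zeta(\lambda')$.

The loop $\gamma_i$ can be drawn in the strip without meeting $a$, and it is nontrivial in $\Gamma$. So $\gamma_i\tilde a\subset V$ and $\tilde a\subset\gamma_iV$. Hence $\gamma_i$ maps the complement of $V$ into $V$. It distorts the visual metric by a factor at most $e^{Cr_i}$, so our arc has length at least $\pi e^{-Cr_i}$.

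Disjoint intervals of labels give disjoint regions $V$, so $\zeta$ is strictly monotone. Finally $x\mapsto Cr_{\lceil4x\rceil}$ is a gauge, by Cauchy condensation. ∎

All fans below come from these, by restricting the interval of labels and changing a compact initial part.

A *piece* is a compact connected smooth subsurface $Z\subset\hat Y$ with no marked point on its boundary and no relatively compact complementary component. Then $Z\cap Y$ is $\pi_1$-injective. Let $\tilde Z\subset\mathbb H^2$ be a component of its preimage, with stabilizer $\Gamma_Z$. We parametrize each boundary circle by $\theta\in\mathbb R/\mathbb Z$, bi-Lipschitz with respect to arc length. A *ray system* on $Z$ consists of the following data.

- Finitely many disjoint fans, which meet $Z$ exactly in their bases. Each has a compact nowhere dense set $\Lambda$ of *used* labels, lying in the interior of $J$ and containing no $\lambda_i$.
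- An equivariant, right-continuous, strictly increasing map $s$ from each component of $\partial\tilde Z$ to the starting points of lifted used lines on that component.

Let $\xi(\theta)$ be the endpoint of the line starting at $s(\theta)$. We require $\xi$ to be tame on each component.

The lifted lines are disjoint and lie outside $\tilde Z$, so $\xi$ weakly preserves the cyclic order of $\partial\tilde Z$. It is nowhere locally constant, so it is injective. If $\theta\ne\theta'$, each of the two arcs between their images contains the image of an interval adjacent to $\theta$. So for each compact subset of $\partial\tilde Z$ there is a gauge $\psi$ with
$$
|\xi(\theta)-\xi(\theta')|\ge\exp(-\psi(1/\delta)) \tag{3.1}
$$
whenever $\theta,\theta'$ in this subset lie on different components or are at distance at least $\delta$.

To *narrow* a fan is to replace it by its restrictions to finitely many disjoint intervals, each meeting $\Lambda$, whose interiors cover $\Lambda$. By narrowing we can avoid finitely many slits, a compact interval of unused labels, and any compact set disjoint from the used lines.

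**Lemma 3.2.** *Let $Y$ be wide, and let $Z$ be empty or a piece with a ray system. Let $K\subset\hat Y$ be compact. Then there are a piece $Z'$ with $Z\cup K\subset\operatorname{int}Z'$ and a finite graph $H\subset\operatorname{int}Z'\setminus\operatorname{int}Z$ with the following properties.*

(i) *The vertices of $H$ have valence at most $3$. The graph meets $Z$ in finitely many univalent vertices, its* feet. *Every marked point of $Z'\setminus Z$ is a univalent vertex.*

(ii) *Cutting $Z'\setminus\operatorname{int}Z$ along $H$ gives annuli $\mathcal A$. The outer boundary of each is a circle of $\partial Z'$. Its inner boundary consists of arcs of $\partial Z$ and sides of edges of $H$.*

(iii) *Choose any product structure on each $\mathcal A$ whose circle coordinate $\theta'$ is bi-Lipschitz on both boundaries, and use it to identify them. Then $Z'$ has a ray system with $\xi'=\xi$ on each half-open arc $[\theta_i,\theta_{i+1})$ of $\partial\tilde Z$ between consecutive feet.*

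(iv) *Given an arc $I\subset\partial\mathbb H^2$ disjoint from the limit set, we may arrange that $\xi'$ maps some interval into a $\Gamma$-translate of $I$.*

*Proof.* Take a compact connected subsurface $Z^0$ containing $Z\cup K$ in its interior. Choose $u_0$ so that the fans miss $Z^0$ for $u\ge u_0$. Narrow them so that there are no slits with $u\le u_0+1$. Add to $Z^0$ the parts $u\le u_0$ of the fans, round the corners, and add the relatively compact complementary components. This is $Z'$. Each fan crosses $Z'\setminus Z$ in a rectangle, its *band*, and never returns. Let $\mathcal L$ be the closed set formed by the used lines.

*Claim. Let $U$ be a component of $\hat Y\setminus(Z'\cup\mathcal L)$. Then $U$ borders on an arc of $\partial Z'\setminus\mathcal L$. For any such arc, we can add a fan in $U$ with base in that arc, after narrowing the other fans.*

First, $U$ contains a fan. If $U$ is a component of $\hat Y\setminus Z'$, this follows from wideness and Lemma 3.1, and $U$ meets no old fan. Otherwise a used line lies in the frontier of $U$. Then $U$ contains a point of an old fan with unused label. So it contains the whole part of that fan outside $Z'$ over an interval of unused labels. This part is itself a fan, with base on $\partial Z'$. In both cases $U$ borders on $\partial Z'$.

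Join the given arc to this fan by a path in $U$. Choose $u_1$ so that the path misses the part $u\ge u_1$ of the fan. Continue the path inside the fan until it reaches the level $u_1$, at a label with no slit below that level. Make it simple, and thicken it to a thin rectangle. The rectangle, followed by the part of the fan above its end, is the new fan. Narrowing makes the old fans disjoint from it. This proves the claim.

For (iv), note that fans coming from strings stay within bounded distance of the convex core. The other fans end in geodesic rays whose endpoints depend continuously and injectively on the label, and the sets $\Lambda$ are nowhere dense. So after narrowing, some half-plane over a subarc of $I$ embeds in $Y$ and misses $Z'$ and all fans. Use the claim to add a fan leading into it.

Now fix the bands. By right-continuity, the set of $\theta$ for which $s(\theta)$ lies in a given band is empty or a half-open arc. Discard the fans for which it is empty. The remaining arcs partition $\partial Z$, and their endpoints will be the feet. By an isotopy in a thin collar of $\partial Z$, following the lift of $s$, let each band start on the closure of its own arc.

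The part of $Z'\setminus Z$ outside the bands consists of finitely many surfaces, which touch $\partial Z$ only at the feet. In each of them choose a spine, and join it by an edge to each foot and each marked point. This is $H$. Cut along $H$, these surfaces become collars of their boundary arcs and circles. Together with the bands, the collars form the annuli $\mathcal A$. This gives (i) and (ii).

The complement in $\partial Z'$ of the ends of the bands consists of *free* arcs and circles. They correspond to the maximal runs of sides of $H$ on the inner boundaries. By the claim, give each of them a new fan, if it does not already have the one added for (iv). In each new fan choose $\Lambda$ of positive Lebesgue measure.

On an arc of $\partial Z$, let $s'$ give the point where the line from $s(\theta)$ leaves $Z'$. On a run of sides of $H$, let $s'$ be the right-continuous inverse of the normalized distribution function of Lebesgue measure on $\Lambda$. This inverse multiplies distances by at least a positive constant. Hence $\xi'$ is tame on each of finitely many half-open arcs. A short interval has at least half of its length in one of these arcs, so $\xi'$ is tame. ∎

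## §4 Extension of partial solutions

We now draw flat surfaces $S(G)$ on pieces of $\hat Y$. The edges of $G$ which run up a collar with coordinates $(\theta,\tau)$ are called *hairs*. They carry a *time* $t$ such that $e^t$ increases at unit speed.

Let a face $\{\operatorname{Re}z>0\}$ be bounded by hairs on both sides from some time on. Choose the origin so that its boundary points of time $t$ are $\pm i(e^t-b)$. Put
$$
t=\log(|z|+b),\qquad\alpha=\arg z,\qquad\omega=\frac{dt}{d\log|z|}=1-be^{-t}. \tag{4.1}
$$
If the face is born at a vertex of time $t_*$, then $b=e^{t_*}$ and $\omega\asymp\min(1,t-t_*)$. If the two sides are drawn as the curves $(a_\pm(t),\tau(t))$, we draw the face by
$$
\theta=a_-(t)+\Bigl(\frac\alpha\pi+\frac12\Bigr)\bigl(a_+(t)-a_-(t)\bigr),\qquad\tau=\tau(t). \tag{4.2}
$$

**Lemma 4.1.** *Suppose that, for some $n=n(t)$,*
$$
\frac{d\tau}{dt}\asymp\frac1n,\qquad\Bigl|\frac{da_\pm}{dt}\Bigr|\lesssim\frac1n,\qquad a_+-a_-\asymp\frac\omega n .
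$$
*Then the drawing is quasi-conformal, with a constant depending only on the implied constants. Where $a_\pm$ are constant, $a_+-a_-=1/n$ and $d\tau/dt=1/(\pi n)$, its dilatation is $\max(\omega,1/\omega)$.*

*Proof.* Use the conformal coordinates $v=\log|z|$ and $\alpha$. Then $\tau_v=\omega\,d\tau/dt$, $\ \tau_\alpha=0$, $\ \theta_\alpha=(a_+-a_-)/\pi$, and $|\theta_v|\le\omega\max|da_\pm/dt|$. ∎

A *dyadic comb* is given by an integer $n$ and times $0\le t_0<t_1<\cdots$ with
$$
t_{j+1}\ge t_j+1,\qquad\sum_j2^{-j}(t_{j+1}-t_j)<\infty .
$$
In particular $t_j=o(2^j)$. At time $t_j$ there are $n_j=2^jn$ hairs, at the points of $(\mathbb Z+\frac12)/n_j$. Each splits in two. During $[t_j,t_j+1]$ the two branches move linearly to the nearest points of $(\mathbb Z+\frac12)/n_{j+1}$, where they stay until $t_{j+1}$.

On $(t_j,t_{j+1})$ we take $d\tau/dt$ to be a fixed constant times $1/n_{j+1}$. All faces are drawn by (4.1) and (4.2), and those present at time $t_0$ have $|b|\le e^{t_0-1}$. By Lemma 4.1 the comb fills a collar of finite height quasi-conformally. Each face converges to a point of some $\mathbb Z/n_j$ on the outer boundary, which we call its *center*.

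A *partial solution* consists of the following data.

1. A piece $Z$ with a ray system.
2. A weighted ribbon graph $G$ and a quasi-conformal homeomorphism $\Phi:S(G)\to\operatorname{int}Z$, which takes the univalent vertices onto the marked points. On a quasi-conformal collar of each boundary circle, $\Phi$ draws a dyadic comb. The integer $n$ is the same for all circles.
3. A locally quasi-conformal homeomorphism $F:\hat Y\to\hat X$ homotopic to $f^{-1}$ on $Y$.

Give the lifted face with center $\theta$ the ideal point $\xi(\theta)$. Since $\xi$ is equivariant, injective and order preserving, the faces around each lifted vertex span a tile. These tiles form a $\Gamma_Z$-invariant weighted tessellation. We require that
$$
|\sigma_e|\le W_e\ \text{ for all }e,\qquad F\circ\Phi\ \text{ is conformal for }c(G).
$$
We also allow $Z=\emptyset$, in which case $F$ is arbitrary.

**Proposition 4.1.** *Let $Y$ be wide, and let a partial solution be given. Let $K\subset\hat Y$, $K^*\subset\hat X$ and $Q\subset S(G)$ be compact, and let $\epsilon>0$. Then there is a partial solution $(Z',G',\Phi',F')$ such that:*

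(i) *$Z\cup K\subset\operatorname{int}Z'$ and $K^*\subset F'(\operatorname{int}Z')$.*

(ii) *Every edge of $G$ whose strip meets $Q$ is kept in $G'$, with its weight and its two tiles. Thus $Q\subset S(G')$. On $Q$ the map $F'\Phi'$ is within $\epsilon$ of $F\Phi$.*

(iii) *Given an arc $I$ disjoint from the limit set, we may arrange that the new tessellation has a vertex in a translate of $I$.*

*Proof.* Enlarge $K$ so that $F(K)$ contains the $\epsilon$-neighborhood of $K^*$. Then (i) will hold as soon as $F'$ is uniformly close to $F$. Apply Lemma 3.2, with $H$ piecewise smooth and with positive angles.

*Step 1: coordinates on the annuli.* Each $\mathcal A$ has a bi-Lipschitz parametrization by $\mathbb R/\mathbb Z\times[0,1]$. Replace $F^*X$ by the product structure within distance $\delta$ of the two boundary circles. As $\delta\to0$, these structures have bounded dilatation and converge in measure to $F^*X$. By Lemma 2.3 we may assume, after a small change of $F$, that $F^*X$ has this form. The structure on $Z$ is unchanged.

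Now identify $\mathcal A$ conformally with $\mathbb R/\mathbb Z\times[0,m]$, where $m$ depends on $\mathcal A$. Call the coordinates $(\theta',\tau')$, with $\tau'=0$ on the inner boundary. By reflection, $\theta'$ is bi-Lipschitz on both boundary circles. Use this product structure in Lemma 3.2(iii).

We shall construct graphs $G_k$ and drawings $\Phi_k$ for all large $k$. Put $N=2^kn$, with $n=1$ if $Z$ is empty. From now on, constants do not depend on $k$.

*Step 2: positions.* Just before time $t_k$, each old collar has $N$ hairs. We suppress all further splitting and continue these hairs to $\partial Z$. If a foot $\theta_i$ lies in $(j/N,(j+1)/N]$, we let the hair at $(j+\frac12)/N$ end at $\theta_i$ and continue along $H$.

Divide each edge of $H$ into $N$ equal parts. At the division points attach new hairs, called *teeth*, alternately on the left and on the right. Prolong by a tooth each univalent vertex of $H$ which is neither a foot nor a marked point. Erase the vertices of valence two.

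The teeth, and the old hairs which do not end at feet, enter $\mathcal A$ at points $a_1,a_2,\dots$ of its inner boundary. Consecutive points are at distance $\asymp1/N$, and each gap between them belongs to one face. Choose a point $b_i$ in each gap: the old center if the face is old, and the middle of the gap otherwise. Then $b_i$ is at distance $\asymp1/N$ from both ends of its gap.

Fix an integer $\kappa$ so large that, with $N'=\kappa N$, all the points $a_i,b_i$ are at least $4/N'$ apart. Let $\chi$ be the piecewise linear homeomorphism of $\mathbb R/\mathbb Z$ which takes the point of $\mathbb Z/N'$ nearest to $b_i$ to $b_i$. It is $2$-bi-Lipschitz, and it moves points by at most $1/N'$. The new ray system is $s'\circ\chi$.

The face containing $b_i$ will get the center $\chi^{-1}(b_i)$. In this way **every old face that is kept keeps its ideal point.**

Each new edge constructed below has a lift whose four surrounding faces have centers in a fixed compact subset of $\partial\tilde Z'$. By (2.1) and (3.1) there is a gauge $\psi$, independent of $k$, such that
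$$
|\sigma_e|\le\psi(n')\quad\text{if these four centers lie in }\mathbb Z/n'. \tag{4.3}
$$
Let $t^*$ be $1$ plus the largest of $\log\psi(N')$ and the times $t_k$ of the old collars. Put $R=e^{t^*}$. The essential point is that
$$
t^*=o(N). \tag{4.4}
$$

*Step 3: the drawing in $Z$ and on $H$.* Keep $G$ and $\Phi$ up to time $t_k$. Run the $N$ hairs on to time $t^*$, with $d\tau/dt\asymp1/N$. During the last unit of time, move to the feet those hairs which end there. By (4.4), the height of the resulting collar tends to the height of the old one. Rescale $\tau$ linearly, so that time $t^*$ corresponds to $\partial Z$.

Give each of the $N$ parts of an edge of $H$ the length $R$, and draw it linearly. The teeth start at time $t^*$.

*Step 4: entering the annuli.* Consider the part of a face which remains to be drawn. It is either a half-plane, or a half-plane minus a half-disk of radius $\asymp R$. Its boundary consists of two rays along hairs, starting at time $t^*$, and a *bottom* of length $\asymp R$. The bottom is the semicircle, or at most four segments of length $R$, or the semicircle together with such segments.

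After scaling by $1/R$, these regions form a compact family. So each has a uniformly quasi-conformal map onto $\{t\ge t^*,\ |\alpha|\le\pi/2\}$ with these properties:

- it is given by the time on the two rays;
- it is given by (4.1), with $|b|\le CR$, for $|z|\ge CR$;
- on the bottom it is any prescribed uniformly bi-Lipschitz map.

We prescribe the map which makes (4.2) agree with Step 3 along the inner boundary of $\mathcal A$.

*Step 5: redistributing the hairs.* In $\mathcal A$ put $\tau'=(t-t^*)/(\pi N')$. The number of points of $(\mathbb Z+\frac12)/N'$ between two consecutive points $\chi^{-1}(b_i)$ is positive and bounded. Split the hair between the corresponding faces into that many hairs, by simple splittings at the times $t^*+1,t^*+2,\dots$. Move them linearly to these points, keeping the widths of the faces $\asymp\omega/N$.

This takes a bounded time, and all motions are $O(1/N)$. So Lemma 4.1 applies with uniform constants. Then let the $N'$ equally spaced hairs run straight until the time
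$$
t_0'=t^*+\pi N'm .
$$
Finish with the dyadic comb with initial number $N'$ and times
$$
t_j'=\max\bigl(t_{j-1}'+1,\ 1+\log\psi(2^{j+1}N')\bigr),\qquad j\ge1 .
$$
Its height is at most
$$
C\sum_{j\ge1}\frac{1+\log\psi(2^{j+1}N')}{2^jN'},
$$
which tends to $0$ because $\psi$ is a gauge. Rescale $\tau'$ linearly so that the total height is $m$. This completes $G_k$ and $\Phi_k:S(G_k)\to\operatorname{int}Z'$. The maps $\Phi_k$ are uniformly quasi-conformal.

*Step 6: the shears.* The edges of $G$ which end before time $t_k$ keep their weights and tiles. Every other edge of $G_k$ either contains a part of $H$, and so has weight at least $R$, or ends at a time $t\ge t^*+1$ and has weight at least $e^{t-1}$.

If the edge contains a part of $H$ or ends before $t_0'$, its four centers lie in $\mathbb Z/N'$, and $W_e\ge R\ge\psi(N')$. If it ends at $t_j'$, they lie in $\mathbb Z/(2^{j+1}N')$, and $W_e\ge\psi(2^{j+1}N')$. For $j=0$ the last inequality holds for large $k$, since $\log\psi(2N')=o(N')$. By (4.3), $|\sigma_e|\le W_e$ for all edges.

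*Step 7: the conformal structure.* Let $c_k=(\Phi_k)_*c(G_k)$. By Proposition 2.1(i), these structures on $Z'$ have uniformly bounded dilatation. We claim that $c_k\to F^*X$ in measure.

Every compact subset of $S(G)$ lies in $S(G_k)$ for large $k$. On it, $\Phi_k$ differs from $\Phi$ only by a rescaling of $\tau$ whose factor tends to $1$. Also $c(G_k)\to c(G)$, by Proposition 2.1(ii). This proves the claim on $Z$.

On $\mathcal A$, fix $\delta>0$. Consider the points with $\delta\le\tau'\le m-\delta$ and $|\alpha|\ge\delta$. The remaining points have area $O(\delta)$. At our points, both $t-t^*$ and $t_0'-t$ are at least a positive constant times $N$, and $|\operatorname{Im}z|\asymp e^t$. So they lie in the strip of a hair ending at $t_0'$, at a distance from its boundary which tends to infinity. For this hair,
$$
|\sigma_e|/W_e\le\psi(2N')\,e^{1-t_0'}\to0 .
$$
By Proposition 2.1(iii) and Lemma 4.1, the dilatation of $c_k$ at these points tends to $1$ uniformly. The claim follows.

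By Lemma 2.3 there are $F_k\to F$ with $F_k^*X=c_k$ on $Z'$. For large $k$, the data $(Z',G_k,\Phi_k,F_k)$ form a partial solution satisfying (i) and (ii). Property (iii) follows from Lemma 3.2(iv), since the centers are dense. ∎

## §5 Harmonic diffeomorphisms between prescribed surfaces

**Theorem 5.1.** *Let $Y$ be a wide complete hyperbolic surface, $X$ a Riemann surface, and $f:X\to Y$ a homeomorphism. Then $f$ is homotopic to a harmonic diffeomorphism of $X$ onto $Y$ if and only if every cusp of $Y$ corresponds under $f$ to a puncture of $X$.*

*Proof.* Necessity is Corollary 1.1. If $\hat Y$ is compact, sufficiency is the theorem of [Sa], [S-Y] and [Lo]. So let $\hat Y$ be noncompact. Take compact exhaustions $K_n$ of $\hat Y$ and $K_n^*$ of $\hat X$. If the limit set is not the whole circle, take arcs $I_n$ which form a basis of its complement.

Start with $Z=\emptyset$ and a diffeomorphism $F$. Apply Proposition 4.1 repeatedly, to get partial solutions $(Z_n,G_n,\Phi_n,F_n)$. The maps $\iota_n=F_n\Phi_n$ are conformal embeddings of $S(G_n)$ whose images contain $K_n^*$.

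After the $n$-th step, choose a compact connected subsurface $Q_n\subset S(G_n)$ such that:

- $Q_n$ contains the $1$-neighborhood of $Q_{n-1}$ and carries the fundamental group $\Gamma_{Z_n}$;
- $K_n^*\subset\iota_n(\operatorname{int}Q_n)$;
- $Q_n$ meets a strip of a tile with a vertex in $\Gamma I_n$.

Use $Q_n$ in the next step, with an error $\epsilon_n$. We choose the errors so small that, for every $n$,
$$
\sum_{j\ge n}\epsilon_j<\operatorname{dist}\bigl(K_n^*,\iota_n(\partial Q_n)\bigr). \tag{5.1}
$$

An edge whose strip meets some $Q_n$ is never changed again. These edges form a graph $G_\infty$ with $S(G_\infty)=\bigcup Q_n$. Their tiles form a weighted tessellation with $|\sigma_e|\le W_e$, invariant under $\bigcup\Gamma_{Z_n}=\Gamma$. Its set of ideal vertices is $\Gamma$-invariant and meets every $I_n$, so it is dense in $\partial\mathbb H^2$. By Proposition 2.1(iv), the Gauss map gives a harmonic diffeomorphism $\mathcal N$ from $S(G_\infty)$, minus its univalent vertices, onto $Y$.

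The maps $\iota_n$ converge locally uniformly to a map $\iota:S(G_\infty)\to\hat X$. By (5.1) and degree theory, $\iota(Q_n)\supset K_n^*$. So $\iota$ is onto. The structures $c(G_n)$ converge boundedly and almost everywhere to $c(G_\infty)$, by Proposition 2.1. A nonconstant limit of uniformly quasi-conformal embeddings is an embedding, and it has the limiting dilatation. Hence $\iota$ is a conformal homeomorphism onto $\hat X$.

Like every $\iota_n$, the map $\iota$ takes the univalent vertices to the corresponding marked points and induces $f_*^{-1}$ on fundamental groups. Thus $h=\mathcal N\circ\iota^{-1}$ is a harmonic diffeomorphism of $X$ onto $Y$ which induces $f_*$. Since $Y$ is aspherical, $h$ is homotopic to $f$. ∎

**Corollary 5.1.** *The conclusion of Theorem 5.1 holds in each of the following cases.*

(a) *$Y$ has finite topological type.*

(b) *The lengths of the closed geodesics of $Y$ have a positive lower bound, and the injectivity radius is bounded above on the convex core.*

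*Proof.* We check that $Y$ is wide. Let $U$ be a component of $\hat Y\setminus K$ which is not relatively compact. In case (a), $U$ contains an end of infinite area, hence a half-plane.

In case (b), if $U$ contains points arbitrarily far from the convex core, it again contains a half-plane. Otherwise $U$ contains points of the core which tend to infinity and lie outside the standard cusp neighborhoods. Minimizing segments from a fixed point to these points subconverge to a minimizing ray $\rho$. This ray lies in the core, does not go deep into any cusp, and has its tail in $U$. Along $\rho$ the injectivity radius lies between two positive constants.

We claim that there is $D$ such that, for all large $t$, the ball of radius $D$ about $\rho(t)$ contains a lasso of length at most $D$ which meets $\rho$ only at its initial point. If not, a sequence of pointed surfaces $(Y,\rho(t_i))$ violating this for $D=i$ subconverges. The limit is a complete hyperbolic surface with a minimizing line, along which the injectivity radius is bounded above and below. Such a surface is neither a plane nor an annulus. So the complement of the line contains a noncontractible simple closed curve. Joining this curve to the line gives a lasso, which persists in $Y$ for large $i$. This is a contradiction.

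Placing these lassos at intervals $3D$ along the tail of $\rho$ gives a string in $U$ with $r_n\le Cn$. ∎

Next we show that the series in the definition of a good string cannot be weakened. Let $Y$ be built from geodesic pairs of pants $P_1,P_2,\dots$, where $P_n$ has cuffs $\gamma_{n-1},\gamma_n,\delta_n$. We assume that $\gamma_0$ and each $\delta_n$ is a cusp or bounds a one-holed torus, and that all these cuffs have bounded length. For $n\geq1$ let $\ell_n>0$ be the length of $\gamma_n$, and put
$$
L_n=\sum_{i=1}^n\bigl(1+\log^+(1/\ell_i)\bigr).
$$

**Theorem 5.2.** *Let $Y$ be as above.*

(i) *If $\sum n^{-2}\log L_n<\infty$, then every homeomorphism $X\to Y$ under which cusps correspond to punctures is homotopic to a harmonic diffeomorphism.*

(ii) *If $\sum n^{-2}\log L_n=\infty$, then every Riemann surface admitting a harmonic diffeomorphism onto $Y$ is parabolic. In particular the conclusion of (i) fails.*

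*Proof.* By the collar lemma, the $\gamma_i$ have disjoint collars of width $\asymp1+\log^+(1/\ell_i)$. The part of $P_n$ outside the collars of its cuffs has bounded diameter.

(i) The surface $\hat Y$ has one end. Take a ray which crosses the collars in turn. In each $P_n$ attach to it a lasso of bounded length around $\delta_n$. Then $r_n\le CL_n$, so every neighborhood of the end contains a good string. Theorem 5.1 applies.

(ii) Let $E$ be the part of $Y$ beyond $\gamma_1$. For $n\geq2$ the distance from $\gamma_1$ to $\gamma_n$ is at least $cL_n$. So $A(r)\le4\pi n$ for $r\le cL_n$. Hence
$$
\int_{cL_1}^\infty\frac{dr}{rA(r)}\ge\sum_{n\ge2}\frac{\log L_n-\log L_{n-1}}{4\pi n}=\infty,
$$
by summation by parts. By Theorem 1.1 the preimage of $E$ is parabolic. The remaining ends are punctures, so $X$ is parabolic.

To see that (i) fails, insert the required punctures and handles into $\mathbb D$ along a sequence tending to one boundary point. This gives a non-parabolic surface homeomorphic to $Y$, with punctures at the cusps. ∎

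**Example 1.** Every Riemann surface of finite topological type admits a harmonic diffeomorphism onto every homeomorphic complete hyperbolic surface without cusps, in every homotopy class of homeomorphisms. The case $X=\mathbb C$ is the theorem of [C-R]. Also, $\mathbb C^*$ admits a harmonic diffeomorphism onto every hyperbolic cylinder. Its Hopf differential is not arbitrary; see [A-T-W, Corollary 4.1].

**Example 2.** Let $Y$ be a regular covering of a closed hyperbolic surface. By Corollary 5.1, every Riemann surface homeomorphic to $Y$ admits a harmonic diffeomorphism onto $Y$. The corollary also applies to $Y=\mathbb C\setminus(\mathbb Z+i\mathbb Z)$, which gives the example in the introduction.

**Example 3.** In Theorem 5.2, let $\gamma_0$ and all $\delta_n$ be cusps. For large $n$ let
$$
\ell_n=\exp\Bigl(-\exp\frac{n}{(\log n)^a}\Bigr),\qquad a>0 .
$$
Let $X$ be the complement of an infinite closed discrete set in $\mathbb D$. Then $X$ admits a harmonic diffeomorphism onto $Y$ if and only if $a>1$.

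**Remark 5.1.** For a general surface of infinite type, we do not know whether wideness is necessary for the conclusion of Theorem 5.1. We also do not determine which parabolic surfaces occur in Theorem 5.2(ii).

## References

[A-B-B-Z] L. Andersson, T. Barbot, F. Béguin and A. Zeghib, *Cosmological time versus CMC time in spacetimes of constant curvature*, Asian J. Math. 16 (2012).

[A-T-W] T. K. K. Au, L.-F. Tam and T. Y. H. Wan, *Hopf differentials and the images of harmonic maps*, arXiv:math/0005276.

[B-B] R. Benedetti and F. Bonsante, *Canonical Wick rotations in 3-dimensional gravity*, Mem. Amer. Math. Soc. 198 (2009).

[B-R] C. J. Bishop and L. Rempe, *Non-compact Riemann surfaces are equilaterally triangulable*, arXiv:2103.16702.

[B-S-S] F. Bonsante, A. Seppi and P. Smillie, *Complete CMC hypersurfaces in Minkowski $(n+1)$-space*, Comm. Anal. Geom. 31 (2023).

[C-R] P. Collin and H. Rosenberg, *Construction of harmonic diffeomorphisms and minimal graphs*, Ann. of Math. 172 (2010).

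[C-T] H. I. Choi and A. Treibergs, *Gauss maps of spacelike constant mean curvature hypersurfaces of Minkowski space*, J. Differential Geom. 32 (1990).

[C-Y] S. Y. Cheng and S. T. Yau, *Maximal space-like hypersurfaces in the Lorentz–Minkowski spaces*, Ann. of Math. 104 (1976).

[G] A. Grigor'yan, *Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds*, Bull. Amer. Math. Soc. 36 (1999).

[Gu] S. Gupta, *Harmonic maps and wild Teichmüller spaces*, J. Topol. Anal. 13 (2021).

[HTTW] Z.-C. Han, L.-F. Tam, A. Treibergs and T. Wan, *Harmonic maps from the complex plane into surfaces with nonpositive curvature*, Comm. Anal. Geom. 3 (1995).

[Hz] E. Heinz, *Über die Lösungen der Minimalflächengleichung*, Nachr. Akad. Wiss. Göttingen (1952).

[Lo] J. Lohkamp, *Harmonic diffeomorphisms and Teichmüller theory*, Manuscripta Math. 71 (1991).

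[M1] V. Markovic, *Harmonic diffeomorphisms and conformal distortion of Riemann surfaces*, Comm. Anal. Geom. 10 (2002).

[M2] V. Markovic, *Harmonic maps and the Schoen conjecture*, J. Amer. Math. Soc. 30 (2017).

[M-R-R] L. Mazet, M. Rodríguez and H. Rosenberg, *Minimal graphs over Riemannian surfaces and harmonic diffeomorphisms*, arXiv:1607.05061.

[Ms] G. Mess, *Lorentz spacetimes of constant curvature*, Geom. Dedicata 126 (2007).

[My] Y. Minsky, *Harmonic maps, length, and energy in Teichmüller space*, J. Differential Geom. 35 (1992).

[S] R. Schoen, *The role of harmonic mappings in rigidity and deformation problems*, Complex Geometry (Osaka, 1990), Dekker, 1993.

[Sa] J. H. Sampson, *Some properties and applications of harmonic mappings*, Ann. Sci. École Norm. Sup. 11 (1978).

[S-Y] R. Schoen and S. T. Yau, *On univalent harmonic maps between surfaces*, Invent. Math. 44 (1978).

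[Tr] A. Treibergs, *Entire spacelike hypersurfaces of constant mean curvature in Minkowski space*, Invent. Math. 66 (1982).

[Wf] M. Wolf, *The Teichmüller theory of harmonic maps*, J. Differential Geom. 29 (1989).

[Wn] T. Y. H. Wan, *Constant mean curvature surface, harmonic maps, and universal Teichmüller space*, J. Differential Geom. 35 (1992).
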